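# Every curve in affine three-space is the intersection of two surfaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** Over an algebraically closed field $k$ of characteristic zero, we prove that every curve in $\mathbb A^3$, with arbitrary singularities, is a set-theoretic complete intersection. So is every height two ideal of $k[[x,y,z]]$. More generally, every effective one-cycle on a smooth quasi-projective threefold has a multiple that is the cycle of a local complete intersection. We also show that every irreducible curve in $\mathbb P^3_{\mathbb C}$ lies on a surface in which its complement is affine. This answers three questions of Hartshorne and Polini.

## 1. Introduction

A curve in three-space is a *set-theoretic complete intersection* if it is the common zero set of two equations. Hartshorne and Polini [14] ask whether every irreducible curve in $\mathbb P^3$ has this property, and they develop necessary conditions. The most basic necessary condition is that two equations suffice in each affine chart, or at least near each singular point. In characteristic zero this is itself a classical open problem, the affine form of Kronecker's problem.

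The best previous results are the following.

- Three equations always suffice in $\mathbb A^3$ (Storch [18], Eisenbud–Evans [8]).
- In characteristic $p>0$, every affine curve is a set-theoretic complete intersection (Cowsik–Nori [6]). The proof uses the Frobenius map.
- In any characteristic, every *local complete intersection* (lci) curve in $\mathbb A^3$ is one (Ferrand [10], Szpiro [19]). Mohan Kumar [16] proved this in $\mathbb A^n$, and [20] treats lci curves in three-dimensional affine schemes.
- For other singularities in characteristic zero, only special classes were known. They include monomial space curves (Herzog, Bresinsky [5]) and certain branches satisfying numerical conditions (Moh [15], Granger–Schulze [12]). Even the single branch $(t^6+t^{31},t^8,t^{10})$ is listed as open in [7, §2].

Two arXiv notes have announced answers: a negative one for $\mathbb A^3$ [9], and a positive one for formal curves [2]. The later literature [7, 12, 21] treats these problems as open. We use neither note, and Theorem 1(a) contradicts the claim of [9].

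Throughout, $k$ is algebraically closed of characteristic zero. Curves have pure dimension one and may be reducible.

**Theorem 1.**

(a) *For every curve $C\subset\mathbb A^3_k$ there are polynomials $f,g$ with $I(C)=\sqrt{(f,g)}$.*

(b) *Every height two ideal of $k[[x,y,z]]$ has the same radical as an ideal generated by two elements.*

Together with [6], part (a) settles the problem for $\mathbb A^3$ over every algebraically closed field. It follows from a statement about all smooth threefolds.

**Theorem 2.** *Let $X$ be a smooth quasi-projective threefold over $k$, and let $\gamma$ be an effective one-cycle on $X$. There are an integer $M\ge1$ and an lci curve $Y\subset X$ whose cycle is $M\gamma$.*

This is an equality of cycles, so $Y$ has the same support as $\gamma$.

**Corollary 3.**

(a) *A curve with components $C_i$ in a smooth affine threefold $X$ over $k$ is the zero set of two functions if and only if $\sum m_i[C_i]=0$ in $\mathrm{CH}^2(X)$ for some positive integers $m_i$.*

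(b) *A reduced curve in $\mathbb A^n_k$, $n\ge3$, whose singularities have embedding dimension at most three is the zero set of $n-1$ polynomials.*

By Theorem 1, the projective problem has no local obstruction. We also remove one of the global obstructions proposed in [14].

**Theorem 4.** *Every irreducible curve $C\subset\mathbb P^3_{\mathbb C}$ lies on a surface $X$ such that $X\setminus C$ is affine.*

By [14, Proposition 5.2], this says that the module $H^2_I(A)$ studied there has codepth at least one. So Questions 7.4, 7.5 and 7.6 of [14] have positive answers over $\mathbb C$.

We do not decide whether every irreducible curve in $\mathbb P^3$ is a set-theoretic complete intersection. Nor do we treat arbitrary curves in $\mathbb A^n$ for $n\ge4$.

**Method.** We resolve the curve by blowing up points, and carry an lci structure down one blow-up at a time. To descend, we need two equations that are global along the exceptional plane. Finding them amounts to making a certain divisor class torsion on a family of plane curves.

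We achieve this by smoothing the nodes of a rational plane curve and using the logarithmic periods that appear. The search for torsion by varying periods is in the spirit of the Betti map [1]. Here we must also control the additive part of a generalized Jacobian, and we do so by reparametrizing branches.

**A thickening operation.** Let $Z$ be an lci curve in a smooth algebraic or analytic threefold. Call a section $F$ of $\mathcal I_Z$, twisted by a line bundle, *adapted* to $Z$ if it vanishes nowhere in the rank two bundle $\mathcal I_Z/\mathcal I_Z^2$. Then locally $\mathcal I_Z=(F,g)$. We write $Z(F,M)$ for the subscheme with ideal
$$(F)+\mathcal I_Z^M,\qquad\text{locally }(F,g^M).$$
It is lci, and its cycle is $M[Z]$.

## 2. Two equations in the projective plane over a disc

Let $\Delta\subset\mathbb C$ be a disc about $0$ with coordinate $x$. Regard $\mathbb C^2$ as the chart $X_0\ne0$ of $\mathbb P^2$.

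**Proposition 5.** *Let $Z\subset\mathbb C^2\times\Delta$ be a nonempty closed lci analytic subspace, finite and flat over $\Delta$. After shrinking $\Delta$, there are an integer $M\geq 1$ and forms $F,G\in\mathcal O(\Delta)[X_0,X_1,X_2]$ such that $F$ is adapted to $Z$ and*
$$V(F,G)=Z(F,M)\quad\text{in }\mathbb P^2\times\Delta .$$

The proof has six steps.

### Step 1. Local data

Let $Z_0$ be the fibre over $0$, with support $S$ and length $d$. At $p\in S$ write its ideal as $I_p=(f_p,g_p)$. Replacing $f_p$ by a general linear combination of $f_p$ and $g_p$, we may assume that the germ $f_p=0$ is reduced. Let $\delta_p$ be its delta invariant, and fix a positive integer $c\ge2\max\delta_p$.

Let $\beta$ run over the branches of all these germs. Let $k_\beta$ be the order of $g_p$ on $\beta$, so that $\sum k_\beta=d$. Choose distinct points $t_\beta\in\mathbb C$ and put
$$R(t)=\prod_\beta(t-t_\beta)^{k_\beta}.$$
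Choose the normalization $\varphi_\beta:(\mathbb C,t_\beta)\to(\mathbb C^2,p)$ of $\beta$ so that $g_p\circ\varphi_\beta=R$. This is possible because both sides are $k_\beta$-th powers of local coordinates.

Fix $N\ge c+\max k_\beta$ so large that the following holds.

> $(*)$ Suppose $\varphi'_\beta\equiv\varphi_\beta \bmod (t-t_\beta)^N$ for all branches $\beta$ at $p$. Then the $\varphi_\beta'$ normalize the branches of a reduced germ $f'_p=0$ with delta invariant $\delta_p$, and $(f'_p,g_p)=I_p$.

To see that such an $N$ exists, take general coordinates $(y,z)$ at $p$. Write $f_p$ as a unit times the product of the factors $z-z_i(y)$, taken over the Puiseux roots supplied by the $\varphi_\beta$. Define $f'_p$ by the same formula using the $\varphi'_\beta$. Then $f_p'-f_p\in\mathfrak m_p^K$, where $K\to\infty$ as $N\to\infty$. For large $K$, finite determinacy shows that the two germs are isomorphic, and Nakayama's lemma gives $(f_p',g_p)=I_p$.

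The conductor of such a germ has colength $2\delta_p$ in the normalization. It therefore contains every function vanishing to order at least $c$ on each branch.

### Step 2. A family of rational curves

Let $W$ be the vector space of tuples $w=(w_\beta)$ of polynomials of degree less than $c$. Define a reparametrization $\varphi_{\beta,w}$ of $\varphi_\beta$ by the substitution $s\mapsto e^{w_\beta/k_\beta}s$ in the local coordinate $s=R^{1/k_\beta}$. It depends holomorphically on $w$, and
$$g_p\circ\varphi_{\beta,w}=e^{w_\beta}R .$$

Put $P=\prod(t-t_\beta)^N$. Let $H_w\in\mathbb C[t]^2$ be the pair of polynomials of degree less than $\deg P$ that agrees with each $\varphi_{\beta,w}$ modulo $(t-t_\beta)^N$. Set $n=\deg P+5$, so that $n>d$, and define
$$\Phi_w=H_w+P\,\mathbf a:\mathbb C\to\mathbb C^2 .$$
Here $\mathbf a$ is a pair of polynomials of degree five, independent of $w$. Extend $\Phi_w$ to a map $\mathbb P^1\to\mathbb P^2$. Write $\Gamma_w$ for its image, and put $\Phi=\Phi_0$ and $\Gamma=\Gamma_0$.

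We choose $\mathbf a$ so that:

1. $\Phi^{-1}(S)=\{t_\beta\}$, and $\Phi$ is an immersion at all other points of $\mathbb P^1$.
2. The singularities of $\Gamma$ outside $S$ are ordinary nodes $\nu_j=\Phi(a_j)=\Phi(a_j')$, for $1\le j\le r$.
3. $|R(a_j)|\ne|R(a'_j)|$ for every $j$.

Such a choice exists. The map is an immersion at $\infty$ when the two leading coefficient vectors of $\mathbf a$ are independent. Moreover, the 1-jets of $\Phi$ at any three distinct points of $\mathbb C\setminus\{t_\beta\}$ can be prescribed freely by varying $\mathbf a$. This gives the following counts.

- Meeting $S$, or failing to be an immersion, imposes two conditions and involves one parameter $t$.
- A nontransverse double point imposes three conditions and involves two parameters.
- A triple point imposes four conditions and involves three parameters.
- The set $\{(t,t'):|R(t)|=|R(t')|\}$ has real dimension three, while $\Phi(t)=\Phi(t')$ imposes four real conditions.

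So the unsuitable $\mathbf a$ lie in a semialgebraic set of positive real codimension.

Each $\Phi_w$ is an immersion at $\infty$, which is the only point mapping to the line at infinity. Hence $\Phi_w$ is birational onto $\Gamma_w$, and $\deg\Gamma_w=n$. The resultant gives an equation $F_w$ of $\Gamma_w$ that is holomorphic in $w$.

For small $w$, the nodes persist, with preimages $a_j(w),a_j'(w)$. After undoing the reparametrization, $(*)$ applies to the branches at the $t_\beta$. The genus formula for $\Gamma$ reads
$$\binom{n-1}{2}=r+\sum_p\delta_p .$$
It shows that $\Gamma_w$ has no further singularities and no further branches through $S$. Thus
$$(F_w,g_p)=I_p,\qquad \frac{g_p\circ\Phi_w}{R}\equiv e^{w_\beta}\pmod{(t-t_\beta)^c}. \tag{1}$$

### Step 3. All nearby curves through $Z$

Since $n>d$, forms of degree $n$ surject onto $\mathcal O_{Z_0}$. After shrinking $\Delta$, the pairs $b=(x,F)$ with $F\in H^0(\mathcal I_{Z_x}(n))$ therefore form a vector bundle over $\Delta$.

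Let $B$ be a small ball about $b_0=(0,F_0)$ in its total space. We shrink $B$ when needed. Let $\pi:\mathcal X\to B$ be the family of curves $F=0$, and put $b(w)=(0,F_w)$.

By (1), flatness and Nakayama's lemma, $Z_B=Z\times_\Delta B$ is a relative effective Cartier divisor on $\mathcal X$. Define
$$\mathcal L=\mathcal O_{\mathcal X}(nZ_B)\otimes\mathcal O_{\mathbb P^2}(-d).$$
It has degree zero on $\Gamma$. We shall find a local section of $x:B\to\Delta$ along which some power of $\mathcal L$ is trivial.

By the Morse lemma with parameters, near $\nu_j$ the family has the form
$$u_jv_j=q_j(b).$$
Choose the labels so that $u_j$ is a coordinate on the branch of $\Gamma$ belonging to $a_j$. Since the nodes persist,
$$q_j(b(w))=0. \tag{2}$$

We claim that
$$dq_1,\dots,dq_r\ \text{ are independent on }\ \ker dx=H^0(\mathcal I_{Z_0}(n))\ \text{ at }b_0. \tag{3}$$
Up to a nonzero factor, $dq_j$ is evaluation at $\nu_j$. Let $\mathfrak c$ be the conductor of $\Gamma$. Adjunction gives $\mathfrak c(n-3)\cong\Phi_*\omega_{\mathbb P^1}$, so
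$$\mathfrak c(-Z_0)(n)\cong\Phi_*\mathcal O_{\mathbb P^1}(3n-2-d).$$
This sheaf has no $H^1$. Hence $H^0(\mathcal O_\Gamma(n))$ surjects onto $\mathcal O_{Z_0}\oplus\bigoplus_j\mathbb C_{\nu_j}$. Every section of $\mathcal O_\Gamma(n)$ lifts to a form, and (3) follows.

### Step 4. A logarithm of $\mathcal L$

The sheaf $\mathcal H=R^1\pi_*\mathcal O_{\mathcal X}$ is a vector bundle with fibres $H^1(\mathcal X_b,\mathcal O)$, and it commutes with base change. Write $\exp:\mathcal H_b\to\operatorname{Pic}\mathcal X_b$ for the exponential map.

We use the following Čech cover. Around each point $Q\in S\cup\{\nu_j\}$, choose a small open neighbourhood $N_Q$ and a smaller closed one. At $\nu_j$, take $|u_j|,|v_j|<2\varepsilon$ and $|u_j|,|v_j|\le\varepsilon$, with $|q_j|<\varepsilon^2$ on $B$. Let $U$ be the complement of the closed neighbourhoods.

On each fibre, $U\cap N_Q$ consists of one annulus for each branch of $\Gamma$ at $Q$. A holomorphic function $\theta$ on these overlaps defines a section $[\theta]$ of $\mathcal H$. A line bundle with generators $\sigma$ on $U$ and $\ell_Q$ on $N_Q$ has cocycle $\ell_Q/\sigma$.

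At $\nu_j$ the two annuli are
$$A_j=\{\varepsilon<|u_j|<2\varepsilon\},\qquad A'_j=\{\varepsilon<|v_j|<2\varepsilon\}.$$
Let $e_j$ be the class of the function that is $1$ on $A_j$ and $0$ elsewhere. The function that is $1$ on $A_j'$ and $0$ elsewhere has class $-e_j$.

Since $\Gamma_w$ is rational, this construction gives the usual isomorphism
$$\partial_w:\bigoplus_Q\widetilde{\mathcal O}_{\Gamma_w,Q}/\mathcal O_{\Gamma_w,Q}\ \xrightarrow{\ \sim\ }\ H^1(\Gamma_w,\mathcal O),$$
where $Q$ now runs over $S$ and the nodes of $\Gamma_w$. The summand of the $j$-th node maps onto $\mathbb Ce_j$.

We may therefore complete $e_1,\dots,e_r$ to a frame of $\mathcal H$. We write sections in this frame as $\xi=(\xi^1,\dots,\xi^r,\xi')$, where $\xi'$ takes values in $\mathbb C^\delta$ and $\delta=\sum\delta_p$.

**Lemma 6.** *There is a holomorphic section $\lambda$ of $\mathcal H$ with $\exp\lambda(b)=\mathcal L|_{\mathcal X_b}$ for all $b$, such that:*

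(i) $\operatorname{Re}\lambda^j(b_0)\ne0$ *for every $j$;*

(ii) *the map*
$$\Psi=(x,q_1,\dots,q_r,\lambda'):B\to\mathbb C^{1+r+\delta}$$
*vanishes at $b_0$ and is a submersion there.*

*Proof.* First consider the subfamily $(\Gamma_w)$. Let $\mathbf 1$ be the meromorphic section of $\mathcal L$ with divisor $nZ_0-d\{X_0=0\}$. Its pullback under $\Phi_w$ has the same divisor as $R^n$. So we can take
$$\sigma=R^{-n}\mathbf 1,\qquad \ell_p=g_p^{-n}\mathbf 1,\qquad \ell_{\nu_j}=\mathbf 1 .$$

The cocycle $\ell_Q/\sigma$ extends to a unit on each normalized branch. It thus has a logarithm $\theta$ that is holomorphic in $w$. At the nodes, $\theta=n\log R$. On the branch $\beta$, formula (1) lets us take $\theta\equiv-nw_\beta$ modulo $(t-t_\beta)^c$. The error lies in the conductor, so
$$[\theta]=-n\,\partial_w(w)+n\sum_j\bigl(\log R(a_j(w))-\log R(a_j'(w))\bigr)e_j. \tag{4}$$

We now extend this logarithm to $B$. By proper base change, the stalk of $R^i\pi_*\mathbb Z$ at $b_0$ is $H^i(\Gamma,\mathbb Z)$. The same holds for the subfamily at $w=0$.

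Since $\Gamma$ is irreducible and $\deg\mathcal L|_\Gamma=0$, the exponential sequence gives a logarithm $\lambda\in H^1(\mathcal X,\mathcal O)$ of $\mathcal L$, after shrinking $B$. On the subfamily, near $w=0$, it differs from $[\theta]$ by an element of $H^1(\Gamma,2\pi i\mathbb Z)$. That element extends over $B$. Subtracting it, we may assume that $\lambda(b(w))$ is given by (4).

Then $\operatorname{Re}\lambda^j(b_0)=n\log|R(a_j)/R(a'_j)|$, which is nonzero by the choice of $\mathbf a$. This proves (i).

Let $\partial'_w:W\to\mathbb C^\delta$ be the last component of $\partial_w$. It is a linear map depending holomorphically on $w$. It is surjective, because $W$ surjects onto $\bigoplus_{p\in S}\widetilde{\mathcal O}_p/\mathcal O_p$. By (4),
$$\lambda'(b(w))=-n\,\partial'_w(w).$$
This vanishes at $w=0$, and its derivative there is the surjection $-n\partial'_0$.

By (2), it follows that $d\lambda'$ is surjective on $\ker dx\cap\bigcap_j\ker dq_j$. Together with (3) and the fact that $x$ is a submersion, this proves (ii). ∎

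### Step 5. The periods of the nodes

**Lemma 7.** *For each $j$ there is a holomorphic section $\mu_j$ of $\mathcal H$ on $B$ such that*
$$\exp\bigl(\tau e_j(b)-\mu_j(b)\bigr)\ \text{ is trivial whenever }\ e^\tau=q_j(b).$$

*Proof.* Put
$$h=\frac{t-a_j}{t-a_j'}\,e^{\psi(t)},$$
where $\psi$ is a polynomial in $1/(t-a_j)$. By interpolation, choose $\psi$ so that $h\equiv1$ modulo the conductor at every singular point other than $\nu_j$. Then $h$ is a holomorphic unit on $\Gamma\setminus\{\nu_j\}$. Its winding number is $1$ around $a_j$ and $-1$ around $a_j'$.

The curve $\Gamma\setminus\{\nu_j\}$ is Stein. By Siu's theorem that a Stein subvariety has a Stein neighbourhood [17], and by Cartan's Theorem B, $h$ extends to a unit on a neighbourhood of this curve in $\mathbb P^2\setminus\{\nu_j\}$. After shrinking $B$, it is a unit on all of $\mathcal X$ outside $\{|u_j|,|v_j|\le\varepsilon\}$.

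The units $u_j/h$ on $A_j$ and $1/(v_jh)$ on $A'_j$ have winding number zero. They therefore have holomorphic logarithms over all of $B$. Let $\mu_j$ be the class of this pair of logarithms.

If $q_j(b)=e^\tau$, then $u_j$ is a unit on $N_{\nu_j}\cap\mathcal X_b$. So the cocycle equal to $u_j/h$ on both annuli defines the trivial bundle. On $A'_j$ it equals $e^\tau/(v_jh)$. Hence it has a logarithm with class $\mu_j(b)-\tau e_j(b)$. ∎

### Step 6. Making $\mathcal L$ torsion

By Lemma 6(i), we can choose signs $s_j=\pm1$ and shrink $B$ so that $\operatorname{Re}(s_j\lambda^j)\le-\eta<0$ on $B$. Put $\mu=\sum s_j\mu_j$, with components $(\mu^1,\dots,\mu^r,\mu')$. We may assume that these are bounded. For a positive integer $m$, define
$$\Psi_m=\Bigl(x,\ \bigl(q_j-e^{s_j(m\lambda^j+\mu^j)}\bigr)_{1\le j\le r},\ \lambda'+\frac{\mu'}m\Bigr).$$
Then $\Psi_m\to\Psi$ uniformly on $B$ as $m\to\infty$.

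By Lemma 6(ii), there is a submanifold through $b_0$ that $\Psi$ maps biholomorphically onto a polydisc about $0$. By the Cauchy estimates and the inverse function theorem, for large $m$ the restriction of $\Psi_m$ to this submanifold has a holomorphic inverse near $0$. Fix such an $m$, and put
$$b_m(x)=\Psi_m^{-1}(x,0,0).$$
This is a holomorphic section of $B\to\Delta$ near $x=0$.

Along this section, set $\tau_j=s_j(m\lambda^j+\mu^j)$. The defining equations say that $e^{\tau_j}=q_j$ and $m\lambda'=-\mu'$. Hence
$$m\lambda=\sum_j s_j(\tau_je_j-\mu_j).$$
By Lemma 7, $\mathcal L^m$ is trivial on every fibre over the section.

Write $b_m(x)=(x,F(x))$. The subspace $Z$ is a Cartier divisor on $V(F)\subset\mathbb P^2\times\Delta$, so $F$ is adapted to $Z$.

On each fibre of $V(F)$ we have $h^0(\mathcal L^m)=h^0(\mathcal O)=1$. By Grauert's base change theorem, $\mathcal L^m$ has a nowhere vanishing section on $V(F)$, after shrinking $\Delta$. Equivalently, $\mathcal O_{V(F)}(md)$ has a section with divisor $mnZ$. This section lifts to a form $G$, because $H^1(\mathbb P^2,\mathcal O(i))=0$ for all $i$.

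Thus $V(F,G)=Z(F,mn)$, which proves Proposition 5. ∎

## 3. Blowing down: proof of Theorem 2

We first record that adapted sections exist algebraically, with prescribed jets.

**Lemma 8.** *Let $Z$ be an lci curve in a smooth quasi-projective threefold. Let $T\subset Z$ be finite, and let $K\ge1$. For each $Q\in T$, prescribe an element of $\mathcal I_Z/\mathfrak m_Q^K\mathcal I_Z$ that is nonzero modulo $\mathfrak m_Q$. For large $l$, some adapted section of $\mathcal I_Z(l)$ has these jets, in given local trivializations of $\mathcal O(1)$.*

*Proof.* Put $\mathcal J=\mathcal I_Z\prod_Q\mathfrak m_Q^K$, and apply Serre's theorems on a projective closure. For large $l$, the jets lift to a global section and $\mathcal J(l)$ is globally generated. At a point of $Z\setminus T$, vanishing in the fibre of $\mathcal I_Z/\mathcal I_Z^2$ imposes two conditions on the lift. Since $\dim Z=1$, a general lift is adapted. ∎

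**Proposition 9.** *Let $\rho:X'\to X$ be the blow-up of a point $p$ on a smooth quasi-projective complex threefold. Let $Z\subset X'$ be an lci curve with no component in the exceptional divisor $E$. Then some positive multiple of $\rho_*[Z]$ is the cycle of an lci curve in $X$.*

*Proof.* We may assume that the finite set $T=Z\cap E$ is nonempty.

*The analytic construction.* Choose coordinates $x,y,z$ at $p$ so that $T$ lies in the chart with coordinates $(x,y/x,z/x)$. In this chart $E$ is given by $x=0$. Since $Z$ is Cohen–Macaulay and has no component in $E$, the function $x$ is a nonzerodivisor on $Z$. So the germ of $Z$ along $T$ is a finite flat lci subspace of $\mathbb C^2\times\Delta$.

Take $F,G,M$ from Proposition 5. Substitute $(X_0,X_1,X_2)=(x,y,z)$ to obtain
$$f=F(x;x,y,z),\qquad g=G(x;x,y,z)\qquad\text{in }\mathbb C\{x,y,z\}.$$
Modulo $x$, these are the binary forms
$$f_0=F(0;0,y,z),\qquad g_0=G(0;0,y,z).$$
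They have no common zero in $\mathbb P^1$, because $V(F,G)$ misses the line at infinity. Hence $x,f,g$ is a regular sequence, and
$$A=\mathbb C\{x,y,z\}/(f,g)$$
is finite and free over $\mathbb C\{x\}$.

Let $\widetilde A$ be the product of the analytic local rings of $Z(F,M)$ at the points of $T$. Over $x\ne0$, the map $\rho$ identifies $V(F,G)$ with $V(f,g)$. So $A\to\widetilde A$ is injective, and $x^a\widetilde A\subset A$ for some $a$.

*Algebraization.* Choose $K$ with $\mathfrak m_Q^K\subset\mathcal I_Z^M+(x^{a+1})$ for all $Q\in T$. By Lemma 8, there is an algebraic section $F_1$, adapted to all of $Z$, with $F_1\equiv F \bmod \mathfrak m_Q^K\mathcal I_Z$ at each $Q\in T$.

Let $Y$ be the scheme-theoretic image of $Z(F_1,M)$ in $X$. Its cycle is $M\rho_*[Z]$, and it is lci away from $p$. It remains to check that it is lci at $p$.

Let $\widetilde A_1$ be the product of the analytic local rings of $Z(F_1,M)$ along $T$. The analytic local ring of $Y$ at $p$ is the image $A_1$ of $\mathbb C\{x,y,z\}$ in $\widetilde A_1$. By the choice of $K$,
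$$\widetilde A/x^{a+1}\widetilde A=\widetilde A_1/x^{a+1}\widetilde A_1$$
as $\mathbb C\{x,y,z\}$-algebras. Thus $x^a\widetilde A_1\subset A_1+x^{a+1}\widetilde A_1$. Nakayama's lemma, applied to $x^a(\widetilde A_1/A_1)$, gives $x^a\widetilde A_1\subset A_1$.

Let $\bar A$ be the common image of $A$ and $A_1$ in the displayed ring. Since $x^{a+1}\widetilde A\subset xA$ and $x^{a+1}\widetilde A_1\subset xA_1$, we obtain
$$A_1/xA_1=\bar A/x\bar A=A/xA=\mathbb C\{y,z\}/(f_0,g_0).$$

Finally, $x$ is a nonzerodivisor on $A_1\subset\widetilde A_1$. So the ideal $J$ of $A_1$ in $\mathbb C\{x,y,z\}$ satisfies $J/xJ\cong(f_0,g_0)$. Hence $J$ has two generators, and $Y$ is lci at $p$. ∎

**Proof of Theorem 2.** First let $k=\mathbb C$, and write $\gamma=\sum m_iC_i$. A finite sequence of point blow-ups makes the strict transforms $\widetilde C_i$ smooth and pairwise disjoint. Choose a section $F_i$ adapted to each $\widetilde C_i$. The disjoint union of the curves $\widetilde C_i(F_i,m_i)$ is lci, with cycle $\sum m_i\widetilde C_i$. Now apply Proposition 9 to the blow-ups in reverse order.

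For general $k$, descend $X$ and $\gamma$ to a countable algebraically closed subfield $k_0$, and embed $k_0$ in $\mathbb C$. The resulting complex curve $Y$ is defined over a finitely generated $k_0$-subalgebra of $\mathbb C$. Over a dense open subset of its spectrum, the fibres are lci with cycle $M\gamma$. Specialize to a $k_0$-point of that open set, and extend scalars to $k$. ∎

## 4. Proofs of Theorem 1 and Corollary 3

**Corollary 3(a).** The cycle of a curve $V(f,g)$ is rationally equivalent to zero. This proves necessity.

Conversely, Theorem 2 gives an lci curve $Y$ with the required support and with $[Y]=0$ in $\mathrm{CH}^2(X)$. We follow the construction of Ferrand and Szpiro [10, 19].

Let $I$ be the ideal of $Y$, and put $L=\det(I/I^2)^{-1}$. A rank two bundle on an affine curve surjects onto any line bundle. So there is an ideal $J$ with $I^2\subset J\subset I$ and $I/J\cong L$. Locally $I=(f,g)$ and $J=(f,g^2)$. Hence $J$ defines an lci curve with cycle $2[Y]$.

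We have $J/I^2\cong L^{-2}$ and an exact sequence
$$0\to L^{2}\to J/IJ\to J/I^2\to0 .$$
So $\det(J/J^2)$ is trivial on $Y$, and therefore on its affine thickening $V(J)$. Thus $\operatorname{Ext}^1(J,\mathcal O_X)$ is cyclic. By Serre's construction, a generator gives an extension
$$0\to\mathcal O_X\to\mathcal E\to J\to0,$$
where $\mathcal E$ is a rank two bundle with $c_1=0$ and $c_2=2[Y]=0$.

Asok and Fasel [3, Theorem 1] proved that rank two bundles on a smooth affine threefold over an algebraically closed field of characteristic not two are determined by $(c_1,c_2)$. Hence $\mathcal E$ is free, and $J$ has two generators. ∎

**Theorem 1(a).** This is the case $X=\mathbb A^3$, where $\mathrm{CH}^2(X)=0$. Here the freeness of $\mathcal E$ also follows from the Quillen–Suslin theorem. ∎

**Theorem 1(b).** We may assume that the ideal $I$ is radical. Embed $O=k[[x,y,z]]/I$ in its normalization $\widetilde O=\prod_i k[[t]]$. Choose $N$ with $t^N\widetilde O\subset\mathfrak m_O^2$.

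On each branch, replace the series $x(t),y(t),z(t)$ by polynomials that agree with them modulo $t^N$ and have no common zero except $t=0$. This changes $x,y,z$ by elements of $\mathfrak m_O^2$. So an automorphism of $k[[x,y,z]]$ carries $I$ to the completed ideal at the origin of the algebraic curve with these polynomial parametrizations. Now apply part (a). ∎

**Corollary 3(b).** By the hypothesis on embedding dimension, $n-3$ general equations of the curve define a threefold that is smooth along the curve. Theorem 2, applied to its smooth locus, gives an lci curve in $\mathbb A^n$ with the same support. Every lci curve in $\mathbb A^n$ is a set-theoretic complete intersection [16, Corollary 5]. ∎

## 5. Proof of Theorem 4

This section is independent of the preceding ones.

**A threefold over $\mathbb P^3$.** Let $\nu:\widetilde C\to C$ be the normalization, and let $\Lambda$ be a line disjoint from $C$. Put
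$$V=\{(c,b,p)\in\widetilde C\times\Lambda\times\mathbb P^3:\ p\text{ lies on the line through }\nu(c)\text{ and }b\}.$$
This is a $\mathbb P^1$-bundle over $\widetilde C\times\Lambda$, with disjoint sections $E=\{p=\nu(c)\}$ and $E'=\{p=b\}$. The kernel of $\operatorname{Pic}V\to\operatorname{Pic}E$ is $\mathbb ZE'$.

The projection $f:V\to\mathbb P^3$ is surjective, and it is quasi-finite outside $E\cup E'$. By the Fulton–Hansen connectedness theorem [11], $f^{-1}(C)$ is connected. As a set it is $E\cup T$, where $T$ is a reduced curve, possibly empty, that is disjoint from $E'$ and has no component in $E$.

Let $H$ and $Q$ be the pullbacks of $\mathcal O_{\mathbb P^3}(1)$ and $\mathcal O_\Lambda(1)$. Then $E\sim H-Q$. Large multiples of $A=H+2Q$ define a morphism that contracts $E'$ to a curve and is an isomorphism elsewhere.

Take $l$ large and divisible, and put $\mathcal S=H^0(\mathcal I_T(lA))$. The sheaf $\mathcal I_T(lA)$ is globally generated. The image of $\mathcal S$ in $H^0(E,lA)$ has codimension bounded independently of $l$.

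By Benoist [4], the degree $e$ hypersurfaces that do not cut an integral curve on a fixed smooth projective surface have codimension tending to infinity with $e$. So the members of $\mathcal S$ that do not cut an integral curve on $E$ have codimension at least two.

Let $\Sigma$ be a member of $\mathcal S$ that is generic over a countable algebraically closed field of definition. By Bertini's theorem it is connected, smooth outside $T$, and smooth at the general points of $T$. Hence it is normal. The curve $D=\Sigma\cap E$ is integral, $D\cup T$ is connected, and on $\Sigma$ we have
$$D^2=l\deg C>0,\qquad H\cdot(E'\cap\Sigma)=0. \tag{5}$$

**Claim.** *Every complete curve in $\Sigma\setminus(D\cup T)$ lies in $E'$.*

By the Hodge index theorem, there are only finitely many such irreducible curves. Let $Z$ be the sum of those not contained in $E'$. It is defined over the function field of $\mathcal S$, so it extends to a divisor $\mathcal Z$ in
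$$\mathcal Y=\{(v,s)\in(V\setminus T)\times\mathcal S:\ s(v)=0\}.$$
Since $\mathcal Y$ is a vector bundle over $V\setminus T$, the class of $\mathcal Z$ is the pullback of some $G\in\operatorname{Pic}V$.

Let $\mathcal Y_E$ be the part of $\mathcal Y$ over $E\setminus T$. The divisor $\mathcal Z\cap\mathcal Y_E$ does not dominate $\mathcal S$. The fibres of $\mathcal Y_E\to\mathcal S$ are integral curves outside codimension two, and they have larger dimension only over a linear subspace of large codimension. So $\mathcal Z\cap\mathcal Y_E$ is pulled back from the affine space $\mathcal S$, and is therefore principal.

Hence $G|_E$ is trivial, and $G=aE'$ for some integer $a$. On $\Sigma$, the divisor $Z-aE'$ is thus linearly equivalent to a combination of components of $T$. It is also disjoint from $D\cup T$. So it has square zero and is orthogonal to $D$. By the Hodge index theorem it is numerically trivial.

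Now (5) gives $H\cdot Z=0$. Since $f$ is quasi-finite outside $E\cup E'$, this forces $Z=0$ and proves the claim.

**Conclusion.** Let $\widetilde\Sigma$ be the minimal resolution of $\Sigma$. The preimage of $C$ in $\widetilde\Sigma$ is a connected curve. Start with the pullback of $D$, which is nef and has positive square, and successively add small positive multiples of adjacent components. After clearing denominators, this gives an effective divisor $P$ whose support is the whole preimage and which has positive degree on each of its components.

Thus $P$ has ample normal bundle. By [13, III, Theorem 4.2], contracting the curves disjoint from $P$ turns $\widetilde\Sigma\setminus P$ into a normal affine surface. By the claim and (5), $f$ contracts all these curves.

Put $X=f(\Sigma)$, a surface containing $f(D)=C$. Then $f$ induces a proper, hence finite, surjection from that affine surface onto $X\setminus C$. By Chevalley's theorem, $X\setminus C$ is affine. ∎
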